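\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathfrak S_n}
\newcommand{\Xx}{\mathsf X}
\newcommand{\Loop}{\mathsf L}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\Mic}{\mathsf M}
\newcommand{\WW}{\mathcal W}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\tL}{\widetilde\Lambda}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\Sym}{\Sigma^{(n)}}
\newcommand{\sHom}{\mathcal Hom}
\DeclareMathOperator{\Hilb}{Hilb}
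\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[String topology and the Hilbert scheme]{String topology of the symmetric product and the Fukaya category of the Hilbert scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By moving cotangent fibres through the diagonal, we compute the wrapped Fukaya category of the Hilbert scheme of $n$ points on the cotangent bundle of a compact Riemann surface $\Sigma$. In characteristic zero it is Morita equivalent to the chains on the based loop space of the orbifold $[\Sigma^n/\Sn]$. It follows that the string topology ring of this orbifold is the symplectic cohomology ring of the Hilbert scheme. In genus one we obtain homological mirror symmetry for a Hitchin system of every rank.
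\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Sigma$ be a compact connected Riemann surface. The singular space $(T^*\Sigma)^n/\Sn$ has two natural smooth models. One is the cotangent bundle of the \emph{symmetric product orbifold}
$$\Xx:=[\Sigma^n/\Sn].$$
The other is the \emph{Hilbert scheme}
$$Y:=\Hilb^n(T^*\Sigma).$$
The real part of its holomorphic symplectic form makes $Y$ a Liouville manifold of dimension $4n$. So it has a symplectic cohomology ring $SH^*(Y)$ and a wrapped Fukaya category $\WW(Y)$. In this paper we compute both of them in terms of loops in $\Xx$. Coefficients are taken in a field $k$ of characteristic zero.

Lupercio, Uribe and Xicot\'encatl put a Chas--Sullivan product on the homology of the loop orbifold $\Loop\Xx$ \cite{LUX2}. By restricting it to the constant loops they found the virtual intersection product \cite{LUX1}. With Gonz\'alez and Segovia they then showed that the virtual ring is the Chen--Ruan ring of $T^*\Xx$ \cite{GLSUX}. Over $\C$ the latter is the cohomology ring of $Y$ \cite{LQW}, as Ruan's hyperk\"ahler resolution conjecture predicts.

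The model for \cite{GLSUX} was the theorem of Viterbo and Abbondandolo--Schwarz \cite{V,AS}, by which the whole string topology ring of a manifold is the symplectic cohomology of its cotangent bundle. The results just quoted involve only constant loops. We prove a statement for all loops, which combines Viterbo's theorem with the passage to the crepant resolution.

The paper is organized as follows. In section 2 we describe the core of $Y$, which has a component for each partition of $n$. We construct a stable polarization, which fixes the gradings and signs of Floer theory throughout. We also state the theorems of Ganatra--Pardon--Shende and Nadler--Shende that translate the problem into sheaf theory. In section 3 we define a functor from local systems on $\Xx$ to microsheaves on the core.

Section 4 contains the main argument. For distinct points $x_1,\dots,x_n$ of $\Sigma$, the product $C_x$ of the cotangent fibres at the $x_i$ is a Lagrangian in $Y$. We show that the functor corepresented by $C_x$ does not change when the points collide. In the limit it contains, as direct summands, the microstalks along all the other components of the core. From this we deduce in section 5 our main result.

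\begin{theorem}\label{A}
For every $\Sigma$ and every $n$ there is an equivalence
$$\Perf\WW(\Hilb^n(T^*\Sigma))\simeq\Perf\big(C_{-*}(\Omega\Sigma;k)^{\otimes n}\rtimes\Sn\big).$$
It takes a product of $n$ distinct cotangent fibres, suitably graded, to the free module of rank one.
\end{theorem}

When $\Sigma=E$ is an elliptic curve, $Y$ is a moduli space of parabolic Higgs bundles of rank $n$ \cite{Gr}. Theorem \ref{A} then gives homological mirror symmetry for this Hitchin system.

\begin{theorem}\label{B}
For $k=\C$ and every $n$,
$$\Perf\WW(\Hilb^n(T^*E))\simeq D^b\Coh\big(\Hilb^n(\C^*\times\C^*)\big).$$
\end{theorem}

In section 6 we return to the loop orbifold and prove the following.

\begin{theorem}\label{C}
There is an isomorphism of graded rings
$$SH^*(\Hilb^n(T^*\Sigma))\cong H_{2n-*}(\Loop[\Sigma^n/\Sn]),$$
with the pair of pants product on the left and the orbifold Chas--Sullivan product on the right.
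\end{theorem}

For $n=1$ Theorem \ref{A} is due to Abouzaid \cite{Ab}. For larger $n$ the closest result that we know is by Honda, Tian and Yuan \cite{HTY}. In positive genus they identify the higher-dimensional Heegaard Floer homology of $n$ cotangent fibres with a Hecke algebra of the surface braid group. Their theory counts curves in $\R\times[0,1]\times T^*\Sigma$ and is meant as a model for Floer theory on a Hilbert scheme. Theorem \ref{A} concerns the Liouville manifold $Y$ itself, and it includes generation.

On the de Rham side, quantizations of Hilbert schemes were related to Cherednik algebras by Kashiwara--Rouquier \cite{KR} and Finkelberg--Ginzburg \cite{FG}, and we use the same presentation of $Y$ by matrices. Our functor is the microlocalization of Laumon's construction \cite{La}. It plays the role of the Fourier--Mukai functor of Bridgeland--King--Reid and Haiman \cite{BKR,H}. Earlier mirror theorems for wrapped categories of holomorphic symplectic manifolds include those for multiplicative hypertoric varieties \cite{GMW} and for log Calabi--Yau surfaces \cite{HK}.

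\section{The Hilbert scheme of the cotangent bundle}

We write $\Sym=\Sigma^n/\Sn$ for the naive symmetric product, $\bar x\in\Sym$ for the image of $x\in\Sigma^n$, and $\Sigma^\circ\subset\Sym$ for the locus of distinct points. Holomorphic and real cotangent bundles are identified by taking real parts.

\subsection{The Liouville structure}
The variety $Y$ is smooth and irreducible, and the form $\sum dy_i\wedge dz_i$ extends from the locus of distinct points to a holomorphic symplectic form on $Y$ \cite{N}. Here $z$ is a coordinate on $\Sigma$ and $y$ is the fibre coordinate. The form has weight one for the action of $\C^*$ that scales the fibres. So $\re\sum y_i\,dz_i$ extends to a Liouville form $\lambda$ whose flow is the action of $\R_{>0}$ (compare \cite{Z}).

Let $\pi\colon Y\to\Sym$ be the Hilbert--Chow map followed by the projection. Let $\Lambda\subset Y$ be the compact subvariety of subschemes whose support lies in the zero section. The function $\sum|y_i|$ is continuous, proper and homogeneous, and it vanishes exactly on $\Lambda$. Hence $Y$ is a real analytic Liouville manifold of finite type with core $\Lambda$.

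It is Liouville homotopic to a Weinstein manifold. Indeed, $Y$ is open in the Hilbert scheme of a ruled surface, so for an invariant K\"ahler metric the Liouville field is the gradient of a moment map $h$. Perturb $h$ near its critical set to a Morse function $h'$ and, as in \cite{Ci}, put $\lambda'=\lambda+i_{\nabla(h'-h)}d\lambda$. The Liouville field of $\lambda'$ is obtained from $\nabla h'$ by an automorphism of $TY$ close to the identity, so it is gradient-like. Adding an increasing function of the radial coordinate at infinity makes $h'$ exhausting.

If the entries of $x\in\Sigma^n$ are the distinct points $z_1,\dots,z_r$ with multiplicities $\mu_1,\dots,\mu_r$, put
$$C_x:=\prod_i\Hilb^{\mu_i}(T^*_{z_i}\Sigma)\cong\C^n.$$
This is a closed $\C^*$-invariant subvariety of $Y$. It meets $\Lambda$ in a single point $o_x$.

\begin{lemma}\label{core}
Both $\Lambda$ and $C_x$ are complex Lagrangian. The point $o_x$ is a smooth point of $\Lambda$, and the intersection there is transverse. Every irreducible component of $\Lambda$ contains some $o_x$.
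\end{lemma}

\begin{proof}
The punctual Hilbert scheme of length $m$ is irreducible of dimension $m-1$ \cite{Br}. So the part of $\Lambda$ over the stratum of $\Sym$ of type $\mu$ is irreducible of dimension $n$, and the closures of these parts are the components.

Near $o_x$ everything is a product over $i$, so we may assume $r=1$ and $z_1=0$. The ideals near $o_x=(z,y^n)$ are the ideals $(z-g(y),f(y))$ with $\deg g<n$ and $f$ monic of degree $n$. In this chart $\Lambda=\{f=y^n\}$ and $C_x=\{g=0\}$. Where $f$ has distinct roots $y_i$, the symplectic form is $\sum dy_i\wedge d(g(y_i))$. It therefore vanishes on $\{g=0\}$ and, by continuity, on every level set of $f$.
\end{proof}

\subsection{A stable polarization}
Let $Q$ be the space of triples $(W,v,X)$, where $W\subset\C^{3n}$ is an $n$-plane, $v\in W$, and $X$ makes $W$ the module of sections of a torsion sheaf on $\Sigma$. Choose a coordinate $z$ on an open set, possibly disconnected, that contains the support. Then $X$ is the endomorphism by which $z$ acts, and a change of coordinate $z'=f(z)$ replaces it by $f(X)$. Thus $Q$ is a complex manifold of dimension $d=3n^2+n$. The support gives a map $c\colon Q\to\Sym$.

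If $P\in\End W$ commutes with $X$, then $\tr(P[A,X])=0$ for all $A$. So the covector $\tr(P\,dX)$ does not depend on the local frame of $W$ used to write it. Under a change of coordinate $P$ becomes $Pf'(X)^{-1}$. These covectors form a closed subset $\ZZ\subset T^*Q$, at whose points $(X,P)$ makes $W$ the module of sections of a sheaf of length $n$ on $T^*\Sigma$. Define subsets of $\ZZ$ by
$$Z=\{v\text{ generates }W\},\qquad \NN=\{P\text{ is nilpotent}\},\qquad\tL=Z\cap\NN.$$
The first is open in $\ZZ$ and the second is closed.

By the matrix description of the Hilbert scheme \cite[Chapter 1]{N}, $Z$ is a submanifold of $T^*Q$ and a fibre bundle over $Y$. Its fibre over a subscheme $S$ is the space of linear injections $H^0(\mathcal O_S)\to\C^{3n}$, and $\tL$ is the preimage of $\Lambda$. The tautological form of $T^*Q$ restricts on $Z$ to the pullback of $\lambda$, as one checks on the dense set where $X$ has distinct eigenvalues. The fibres have dimension $3n^2$, which is the codimension of $Z$. Hence \emph{$Z$ is coisotropic and its null leaves are the fibres of $Z\to Y$}.

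The fibres are $4n$-connected, so there is a smooth section $\iota\colon Y\to Z$, unique up to homotopy. It embeds $Y$ in $T^*Q$ and preserves the Liouville forms. The tangent spaces of the fibres form a Lagrangian subbundle $\sigma$ of its symplectic normal bundle. We give $Y$ the stable polarization obtained by subtracting $\sigma$ from the polarization of $T^*Q$ by cotangent fibres.

\subsection{Microsheaves}\label{micro}
A sheaf means an object of the unbounded derived $\infty$-category of sheaves of $k$-vector spaces, and all functors are derived. We follow \cite{KS} for the microsupport $\MS$ and for $\mu hom$; see \cite{RS,NS} for the unbounded setting.

Identify the contact manifold $T^*Q\times\R$ with $\{\tau=1\}\subset T^*(Q\times\R)$, where $\tau$ is dual to the coordinate $t$ of $\R$, and regard $T^*Q$ as its subset $\{t=0\}$. For sheaves $F$ on $Q$ and $\GG$ on $Q\times\R$ put
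$$\mu(F,\GG):=\mu hom(F\boxtimes k_{\{0\}},\GG)|_{T^*Q}.$$

Microsheaves on a stably polarized manifold are defined in \cite{Sh,NS} as follows. One embeds the contactization in a cosphere bundle, thickens it along the Lagrangian normal bundle, and takes the usual microsheaves supported in the thickening. For the embedding $\iota$ such a thickening is $Z\times\R$, so that
$$\mu sh_\Lambda=\iota^{-1}\mu sh_{\tL}.$$
We put $\Mic=\pi_*\mu sh_\Lambda$. This is a sheaf of presentable stable categories on $\Sym$. We write $\Hom_U$ for morphisms in $\Mic(U)$.

Since $\tL$ is open in $\NN$, a sheaf $F$ on $c^{-1}(U)$ with $\MS(F)\subset\NN$ defines, through $F\boxtimes k_{\{0\}}$, an object of $\Mic(U)$. We denote it again by $F$. This functor preserves colimits. If $G\in\Mic(U)$ is represented by a sheaf $\GG$, then
\begin{equation}\label{hom}
\Hom_U(F,G)=\Gamma\big(\Lambda\cap\pi^{-1}U,\ \iota^{-1}\mu(F,\GG)\big).
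\end{equation}
Near $\iota(\Lambda)$ both microsupports lie in the coisotropic $Z\times\R$. So by \cite[Corollary 6.4.3]{KS} the sheaf $\mu(F,\GG)$ is locally constant there along the fibres of $Z\to Y$.

We use two results from the literature. The first is the comparison theorem \cite[Theorem 1.4]{GPS}.

\begin{theorem}[Ganatra--Pardon--Shende]\label{GPS}
Let $Y$ be a stably polarized real analytic Liouville manifold whose core $\Lambda$ is subanalytic and isotropic. Suppose that each component of the smooth Lagrangian locus of $\Lambda$ has a cocore, that is, a properly embedded conical Lagrangian disc which meets $\Lambda$ once, transversally, at a point of that component. Then $\Perf\WW(Y)^{op}$ is equivalent to the category of compact objects of $\mu sh_\Lambda(\Lambda)$. A cocore goes to an object corepresenting the microstalk at its centre.
\end{theorem}

Its hypotheses hold for our $Y$ by Lemma \ref{core}. The second is the antimicrolocalization theorem of \cite{NS} (see also \cite[\S7]{GPS}). It represents a microsheaf on the thickened core by a sheaf with microsupport in the double, which consists of the thickened core and a small Reeb push-off, joined along their boundaries. We need only the following consequence.

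\begin{theorem}[Nadler--Shende]\label{NS}
For every $G\in\Mic(\Sym)$ there are a sheaf $\GG$ on $Q\times\R$, a neighbourhood $O$ of $\iota(\Lambda)$ in $T^*Q$, and $\epsilon>0$, such that
\begin{enumerate}
\item off the zero section, $\MS(\GG)$ lies in $\{\tau>0\}$ and in a countable union of conic isotropic submanifolds;
\item in $O\times(-\epsilon,\epsilon)$ the set $\MS(\GG)$ is contained in $\tL\times\{0\}$, and $\GG$ represents $G$.
\end{enumerate}
\end{theorem}

\section{Local systems on the symmetric product}

Let $\tQ$ be the manifold of points of $Q$ together with a complete flag of submodules of $W$. Forgetting the flag, and recording the supports of its successive quotients, we get maps
$$Q\xleftarrow{\ p\ }\tQ\xrightarrow{\ \chi\ }\Sigma^n.$$
In a local frame of $W$, the map $p$ is the product of the Grothendieck--Springer map for $\mathfrak{gl}_n$ with the identity of a manifold. So $p$ is proper and small, and $\chi$ is a submersion.

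\begin{lemma}\label{cov}
Let $u\in\tQ$, $\zeta\in T^*_{p(u)}Q$ and $a\in T^*_{\chi(u)}\Sigma^n$ satisfy $p^*\zeta=\chi^*a$. Then $\zeta\in\ZZ$, and $\zeta\in\NN$ if and only if $a=0$.
\end{lemma}

\begin{proof}
In the product description $\chi$ does not depend on the second factor, so $\zeta=\tr(P\,dX)$ for some matrix $P$. Conjugating $X$ and the flag together does not change $\chi$. Hence $\tr(P[A,X])=0$ for all $A$, that is, $[X,P]=0$. Varying $X$ with the flag fixed gives $\tr(PA)=\sum a_iA_{ii}$ for all upper triangular $A$. So $P$ is upper triangular with diagonal $a$.
\end{proof}

For an open set $U\subset\Sym$ with preimage $\widetilde U\subset\Sigma^n$, let $\Loc(U)$ be the category of $\Sn$-equivariant locally constant sheaves on $\widetilde U$. Thus $\Loc(\Sym)$ is the category of local systems of complexes on $\Xx$.

Put $\widehat Q=Q\times_{\Sym}\Sigma^n$, with projections $\hat p$ and $\hat\chi$. The map $\tQ\to\widehat Q$ is a small resolution. So the direct image $\mathcal I$ of the constant sheaf is, up to shift, the intersection complex of $\widehat Q$, and it is therefore $\Sn$-equivariant. Following Laumon \cite{La}, for $L\in\Loc(U)$ set
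$$\Phi(L):=\big(\hat p_*(\mathcal I\otimes\hat\chi^{-1}L)\big)^{\Sn}.$$
If $L$ is induced from a non-equivariant local system $L'$ on $\widetilde U$, the projection formula gives $\Phi(L)=p_*\chi^{-1}L'$. The microsupport of this sheaf lies in $\NN$, by Lemma \ref{cov} and \cite[Proposition 5.4.4]{KS}. Every $L$ is a retract of an induced local system, because $n!$ is invertible. So we get a colimit preserving morphism of sheaves of categories
$$\Phi\colon\Loc\longrightarrow\Mic.$$

Over $\Sigma^\circ$ the map $\Lambda\to\Sym$ is an isomorphism, $\tL$ is open in the zero section of $T^*Q$, and $\Phi(L)=c^{-1}L$. Microsheaves along the zero section are local systems. Hence \emph{$\Phi$ is an equivalence over $\Sigma^\circ$}. For $G\in\Mic(U)$ we call the stalks of the corresponding local system on $U\cap\Sigma^\circ$ the \emph{generic stalks} of $G$.

A \emph{standard neighbourhood} $B$ of $\bar x$ is obtained by choosing disjoint discs around the distinct entries of $x$. Its preimage $\widetilde B$ is a disjoint union of polydiscs, one for each point of the orbit of $x$. For such a polydisc $D$ let $E_D\in\Loc(B)$ be induced from $k_D$, and put
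$$F_D:=\Phi(E_D)=p_*k_{\chi^{-1}(D)}.$$
We have $\Hom_B(E_D,L)=\Gamma(D,L)$, so $E_D$ is a compact generator of $\Loc(B)$. Let $E\in\Loc(\Sym)$ be induced from $k_{\Sigma^n}$, and let $F=\Phi(E)=p_*k$. Then $E|_B=\bigoplus_DE_D$.

If $B'\subset B\cap\Sigma^\circ$ is standard and $D'\subset D$ is a polydisc over $B'$, then $F_{D'}$ is a summand of $F_D|_{B'}$. This gives a map, natural in $G$,
\begin{equation}\label{res}
\Hom_B(F_D,G)\longrightarrow\Hom_{B'}(F_{D'},G),
\end{equation}
whose target is a generic stalk of $G$.

\begin{definition}
An object $G\in\Mic(U)$ is \emph{unramified} if, for each $\bar x\in U$ and every small enough standard neighbourhood $B$ of $\bar x$, all the maps \eqref{res} are isomorphisms.
\end{definition}

This property is local and passes to retracts.

\section{Moving cotangent fibres through the diagonal}

Our goal in this section is to show that every $G\in\Mic(\Sym)$ is unramified. The reason is Lemma \ref{cov}: a covector $a$ on $\Sigma^n$ along which the morphisms to $G$ jump would be the list of eigenvalues of a nilpotent matrix. To make this precise we write $\mu hom$ in terms of vanishing cycles. We then cut off the non-compact fibres of $Z\to Y$ without creating new covectors.

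\subsection{A formula for $\mu hom$}
For a sheaf $A$ on a space with a real coordinate $s$, write
$$\varphi(A):=(\Gamma_{s\ge0}A)|_{s=0}.$$
The functor $\varphi$ commutes with proper direct images, and $\varphi(A)$ is supported where $ds\in\MS(A)$.

Fix a Riemannian metric on $Q$. Let $N_0$ be the manifold of triples $(m,\xi,\ell)$ with $m\in Q$, $\xi\in T_m^*Q$, and $\ell\in T_mQ$ shorter than the injectivity radius. Put $m'=\exp_m\ell$ and consider the submersion
$$f\colon N_0\times\R\to Q\times\R,\qquad f(m,\xi,\ell,s)=(m',\,s-\langle\xi,\ell\rangle).$$

\begin{lemma}\label{phase}
Let $A$ be a constructible sheaf on $Q$, and let $\mathbb DA$ be its Verdier dual, pulled back to $N_0\times\R$ by $m$. For any sheaf $\GG$ on $Q\times\R$ there is a natural isomorphism
$$\mu(A,\GG)\cong\varphi(\mathbb DA\otimes f^{-1}\GG)|_{\ell=0}.$$
\end{lemma}

\begin{proof}
Let $K$ be a sheaf on a vector bundle $V$, with specialization $\nu K$ and microlocalization $\mu K$ along the zero section. Let $r\colon V\oplus V^*\to V$ be the projection and $H=\{(e,\xi):\langle\xi,e\rangle\ge0\}$. We claim that
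$$(\Gamma_Hr^{-1}K)|_{e=0}\cong\mu K.$$
Specialization along $\{e=0\}$ preserves the restriction to $\{e=0\}$, commutes with $r^{-1}$, and preserves the property of being supported in $H$. So the left side maps to $(\Gamma_Hr^{-1}\nu K)|_{e=0}$. This is the Fourier--Sato transform of $\nu K$ \cite[\S3.7]{KS}, which is $\mu K$.

To compute stalks, trivialize $V$ and take a neighbourhood $U_1\times U_2$ of $(0,\xi)$ with $U_2$ convex. The complement of $H$ in it projects with convex fibres onto the complement in $U_1$ of the polar cone $U_2^\circ$. So the stalk of the left side is $\varinjlim\Gamma_{U_2^\circ}(U_1,K)$. This is the stalk of $\mu K$ by \cite[Theorem 4.3.2]{KS}, and the claim follows.

By \cite[Propositions 3.4.4 and 4.3.4]{KS}, $\mu hom(A\boxtimes k_{\{0\}},\GG)$ is the microlocalization of $\mathbb DA\boxtimes\GG$ along $\{m'=m,\ t=0\}\subset Q\times Q\times\R$. Apply the claim to the tubular neighbourhood with fibre coordinates $(\ell,t)$, restrict to $\tau=1$, and put $s=t+\langle\xi,\ell\rangle$.
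\end{proof}

\subsection{The cut-off}
Fix $G\in\Mic(\Sym)$, and take $\GG$, $O$ and $\epsilon$ from Theorem \ref{NS}. Shrink $O$ so that $O\cap\ZZ\subset Z$. Choose a smooth function $\rho_0\ge0$ on $T^*Q$ which is the squared distance to $\iota(Y)$ near $\iota(\Lambda)$, is positive on $\tL\setminus\iota(\Lambda)$, and equals $1$ outside a compact subset of $O$. If $R_0<1$ is small enough, then for $0<R<R_0$
$$\tL_R:=\tL\cap\{\rho_0\le R\}$$
is a bundle of closed discs over $\Lambda$, and at its boundary points $d\rho_0$ does not vanish on the fibres of $Z\to Y$. We also take $\sqrt{R_0}$ smaller than the injectivity radius on the projection of $\{\rho_0\le R_0\}$ to $Q$.

Put $\rho=\rho_0(m,\xi)+|\ell|^2$ and
$$N=\tQ\times_Q\{\rho<R_0\}\subset\tQ\times_QN_0.$$
This is a manifold, and $\chi\colon N\to\Sigma^n$ is a submersion, with fibres $N_x$. Let $\GG^\natural$ be the pullback of $f^{-1}\GG$ to $N\times\R$. The map
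$$(\chi,\rho,s)\colon N\times\R\to\Sigma^n\times(-\infty,R_0)\times\R$$
is proper. Let $\KK'$ be the direct image of $\GG^\natural$. We denote the first two components of a covector on the target by $a$ and $\nu$.

\begin{lemma}\label{est}
\begin{enumerate}
\item Over $|s|<\epsilon$, a covector of $\MS(\KK')$ with $\nu=0$ has $a=0$.
\item Let $x\in\Sigma^n$. For almost every $R\in(0,R_0)$, all covectors of $\MS(\KK')$ over some neighbourhood of $(x,R,0)$ have $\nu=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Propositions 5.4.4 and 5.4.5]{KS} and Theorem \ref{NS}(1), a nonzero covector of $\MS(\KK')$ is of one of two kinds. A covector of the first kind pulls back to zero at some point. Then it lies over a critical value of $(\chi,\rho)$, and it has $\nu\ne0$. A covector of the second kind is a positive multiple of $(a,\nu,1)$, where at some point of $N\times\R$ we have
\begin{equation}\label{crit}
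\eta\,dm'-d\langle\xi,\ell\rangle=\chi^*a+\nu\,d\rho,\qquad (m',\eta,\,s-\langle\xi,\ell\rangle)\in\MS(\GG).
\end{equation}
Take local coordinates on $Q$, and use $u\in\tQ$, $\xi$ and $m'$ as independent variables. Then $m=p(u)$ and $\ell=\ell(m,m')$. The three components of the equation in \eqref{crit} are
\begin{equation}\label{comp}
\ell=-\nu\,\partial_\xi\rho_0,\qquad \eta=\xi\,\partial_{m'}\ell+\nu\,\partial_{m'}|\ell|^2,\qquad p^*\zeta=\chi^*a,
\end{equation}
where $\zeta:=-\xi\,\partial_m\ell-\nu\,\partial_m\rho$. By Lemma \ref{cov}, $(m,\zeta)\in\ZZ$.

(1) If $\nu=0$, then $\ell=0$ and $\eta=\zeta=\xi$. The point $(m,\xi)$ is in $O$, so for $|s|<\epsilon$ it is in $\tL\subset\NN$ by Theorem \ref{NS}(2). Lemma \ref{cov} now gives $a=0$.

(2) We ask that $R$ be a regular value of $\rho|_{N_x}$, and that \eqref{crit} have no solution over $(x,R,0)$ with $\nu\ne0$. Let us check that almost every $R$ has these properties.

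The pullback of $\MS(\GG)$ to $N_x\times\R$ is covered, off the zero section, by countably many conic Lagrangians, each given by a generating family. That is, each consists of multiples of $d\theta$ at the points where a smooth function $\theta$ vanishes together with its derivatives in some auxiliary variables. Suppose that $ds+\nu\,d\rho$ is such a covector, with $s=0$, $\nu\ne0$ and $d\rho\ne0$. Then $\{\theta=s=0\}$ is smooth at the corresponding point, and this point is critical for the restriction of $\rho$ to it. By Sard's theorem the values of $\rho$ at such points form a null set.

Fix such an $R$. By properness there are no covectors of the first kind near $(x,R,0)$. Suppose that there is a sequence of solutions of \eqref{crit} with $\nu_j\ne0$, over points tending to $(x,R,0)$. After passing to a subsequence, the points converge in $N\times\R$. The $\eta_j$ are bounded, because $\MS(\GG)$ contains no nonzero covector with $\tau=0$, so we may assume that they converge too. At the limit $d\rho$ is independent of $\chi^*T^*\Sigma^n$, so $(a_j,\nu_j)$ converges. The limit solves \eqref{crit}, and by the choice of $R$ we get $\nu_j\to0$. As in (1), the limit point has $\ell=0$ and $(m,\xi)\in\tL$, and now $\rho_0(m,\xi)=R$.

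Both $(m'_j,\eta_j)$ and $(m_j,\zeta_j)$ tend to $(m,\xi)$. For large $j$ both lie in $Z$, the first by Theorem \ref{NS}(2) and the second because $O\cap\ZZ\subset Z$. We have $\ell=m'-m+O(|m'-m|^2)$, and hence $\partial_m\ell+\partial_{m'}\ell=O(|m'-m|^2)$. So \eqref{comp} gives
$$(m'_j,\eta_j)-(m_j,\zeta_j)=\nu_j\,(-\partial_\xi\rho_0,\ \partial_m\rho_0)+O(\nu_j^2).$$
Divide by $\nu_j$ and pass to the limit. Since $Z$ is a submanifold, the Hamiltonian vector field of $\rho_0$ is tangent to $Z$ at $(m,\xi)$. Equivalently, $d\rho_0$ vanishes there on the null directions of $Z$, which are the directions of the fibre of $Z\to Y$. This contradicts the choice of $R_0$.
\end{proof}

\subsection{Collision of the fibres}
We can now compare generic stalks with what happens over the diagonals.

\begin{proposition}\label{key}
Let $G\in\Mic(\Sym)$. Then $G$ is unramified. For every $x\in\Sigma^n$, the microstalk of $G$ at $o_x$ is, up to shift, a direct summand of a generic stalk of $G$.
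\end{proposition}

\begin{proof}
Choose $R$ satisfying Lemma \ref{est}(2) for all the points of the orbit of $x$. Define a sheaf on $\Sigma^n$ by
$$\Psi:=\chi_*\big(\varphi(\GG^\natural)\otimes k_{\rho\le R}\big)[2d].$$
The first equation of \eqref{comp}, with $\nu=0$, shows that $\varphi(\GG^\natural)$ and $\varphi(\GG^\natural|_{N_x\times\R})$ are supported in $\{\ell=0\}$. We have $\mathbb DF_D=F_D[2d]$. So Lemma \ref{phase} and the properness of $p$ give, for every standard $B$ and every polydisc $D$ over it,
\begin{equation}\label{psi}
\Gamma(D,\Psi)=\Gamma\big(\tL_R|_B,\ \mu(F_D,\GG)\big)=\Hom_B(F_D,G).
\end{equation}
The second equality follows from \eqref{hom}, since $\mu(F_D,\GG)$ is constant on the discs of $\tL_R\to\Lambda$. Under \eqref{psi} the map \eqref{res} is the restriction $\Gamma(D,\Psi)\to\Gamma(D',\Psi)$.

Let $\KK$ be the direct image of $\KK'\otimes k_{\rho\le R}$ on $\Sigma^n\times\R$. Near $(x,R,0)$ all covectors of $\MS(\KK')$ have $a=0$ and $\nu=0$, by Lemma \ref{est}. So near that point $\KK'$ is pulled back from the $s$-axis \cite[Proposition 5.4.5]{KS}. This has two consequences.

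First, applying $\varphi$ to $\KK'$ commutes with tensoring by $k_{\rho\le R}$, both over a neighbourhood of $x$ and after restriction to $x$. Hence near $x$ we have $\Psi=\varphi(\KK)[2d]$. Also, by base change and Lemma \ref{phase},
\begin{equation}\label{fib}
\varphi(\KK|_{\{x\}\times\R})[2d-2n]=\Gamma\big(\tL_R,\ \mu(F_x,\GG)\big),\qquad F_x:=p_*k_{\chi^{-1}(x)}.
\end{equation}

Second, the microsupport of $\KK'\otimes k_{\rho\le R}$ has $a=0$ near $(x,R,0)$. Together with Lemma \ref{est}(1) and the estimate for proper direct images, this shows that $\MS(\KK)\subset\{a=0\}$ near $(x,0)$. So near $(x,0)$ the sheaf $\KK$ is pulled back from the $s$-axis as well.

It follows that $\Psi$ is constant near $x$, and likewise near the other points of its orbit. By \eqref{psi}, $G$ is unramified. It also follows that $\Psi_x$, which is isomorphic to a generic stalk of $G$, is a shift of \eqref{fib}.

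Let $Q_x\subset c^{-1}(\bar x)$ be the closed submanifold where $X$ is semisimple. Transversally to $Q_x$, the map $\chi^{-1}(x)\to c^{-1}(\bar x)$ is the Springer resolution of the nilpotent cone of $\prod_i\mathfrak{gl}_{\mu_i}$. It is semismall, and its fibres over $Q_x$ are irreducible, of dimension half the codimension of $Q_x$. By the decomposition theorem \cite{BM}, a shift of $k_{Q_x}$ is a direct summand of $F_x$. So a shift of
$$\Gamma\big(\tL_R,\ \mu(k_{Q_x},\GG)\big)$$
is a direct summand of a generic stalk.

The conormal bundle of $Q_x$ is the part of $\ZZ$ over $Q_x$. Its intersection with $Z$ is therefore the preimage of $C_x$. By Lemma \ref{core} it meets $\tL$ cleanly, along the fibre over $o_x$. After a contact transformation, two cleanly intersecting Legendrians are locally the $1$-jets of zero and of a Morse--Bott function. So $\mu(k_{Q_x},\GG)$ is a local system on that fibre, whose stalk is a shift of the microstalk of $G$ at $o_x$ (see \cite[\S7.5]{KS}). The fibre of $\tL_R$ is a closed disc, and the second assertion follows.
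\end{proof}

\begin{cor}\label{cons}
An object of $\Mic(\Sym)$ that vanishes over $\Sigma^\circ$ is zero.
\end{cor}

\begin{proof}
Its microstalks at all the points $o_x$ vanish. Microstalks are locally constant on the smooth locus of $\Lambda$, and by Lemma \ref{core} each connected component of that locus contains some $o_x$. So the support lies in the singular locus of $\Lambda$, which is isotropic of less than half dimension. By the involutivity theorem \cite[Theorem 6.5.4]{KS} the support is empty.
\end{proof}

\section{The wrapped Fukaya category of the Hilbert scheme}

We first compare morphisms, and then objects.

\begin{lemma}\label{ff}
The functor $\Phi\colon\Loc(U)\to\Mic(U)$ is fully faithful for every open $U$, and the objects of its image are unramified.
\end{lemma}

\begin{proof}
Locally every $L$ is a retract of $E\otimes M$ for a complex of vector spaces $M$. The object $\Phi(E\otimes M)$ is defined over all of $\Sym$. So $\Phi L$ is unramified by Proposition \ref{key}.

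For small standard $B$, both sides of
$$\Hom_B(E_D,L)\to\Hom_B(F_D,\Phi L)$$
restrict isomorphically to the generic stalk of $L$, so this map is an isomorphism. Summing over $D$, we see that the map of sheaves $\sHom(E,L)\to\sHom(F,\Phi L)$ is an isomorphism on stalks, and hence an isomorphism. Now $E$ generates $\Loc(B)$ for every standard $B$, and $\Phi$ preserves colimits. So $\Phi$ is fully faithful over standard open sets, and therefore over all open sets.
\end{proof}

\begin{proposition}\label{equiv}
The functor $\Phi\colon\Loc(\Sym)\to\mu sh_\Lambda(\Lambda)$ is an equivalence.
\end{proposition}

\begin{proof}
Let $G\in\Mic(\Sym)$. For an open set $U$ let $\mathcal S(U)$ be the space of pairs $(L,\alpha)$, where $L\in\Loc(U)$ and $\alpha\colon\Phi L\to G|_U$ is an isomorphism over $U\cap\Sigma^\circ$. This is a sheaf of spaces on $\Sym$.

For such a pair, both $\Phi L$ and $G$ are unramified. So $\alpha$ induces an isomorphism $\sHom(F,\Phi L)\to\sHom(F,G)$. As in Lemma \ref{ff}, it follows that
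$$\Hom_U(L',L)\cong\Hom_U(\Phi L',G)\qquad\text{for all }L'\in\Loc(U).$$
This universal property shows that $\mathcal S(U)$ is empty or contractible.

Next let $B$ be a standard neighbourhood so small that the maps \eqref{res} are isomorphisms for $G$. Over $B$ the functor $\Phi$ has a right adjoint. Let $L$ be its value on $G|_B$, and let $\alpha$ be the counit. By Lemma \ref{ff}, $\alpha$ induces an isomorphism on $\Hom_B(F_D,-)$. The maps \eqref{res} are isomorphisms for $\Phi L$ too, since they are the restrictions $\Gamma(D,L)\to\Gamma(D',L)$. Hence $\alpha$ is an isomorphism on generic stalks, and $\mathcal S(B)$ is not empty.

So $\mathcal S$ has a global section $(L,\alpha)$. The cone of $\alpha$ is zero by Corollary \ref{cons}. Thus $\Phi$ is essentially surjective, and it is fully faithful by Lemma \ref{ff}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The category $\Loc(\Sym)$ consists of the local systems on the connected space $B\Xx=\Sigma^n\times_{\Sn}E\Sn$. So it is the category of modules over
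$$C_{-*}(\Omega B\Xx)\simeq C_{-*}(\Omega\Sigma)^{\otimes n}\rtimes\Sn,$$
and the free module corepresents the stalk. Inversion of loops identifies this algebra with its opposite. Now take compact objects in Proposition \ref{equiv} and apply Theorem \ref{GPS}. For $\bar x\in\Sigma^\circ$ the cocore $C_x$ corepresents the generic stalk, so it goes to the free module.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
For an elliptic curve the algebra is $\C[\mathbb Z^{2n}]\rtimes\Sn$. Its perfect modules form the derived category of $\Sn$-equivariant coherent sheaves on $(\C^*\times\C^*)^n$. By \cite{BKR,H} this is $D^b\Coh(\Hilb^n(\C^*\times\C^*))$.
\end{proof}

\begin{cor}\label{onto}
A nonempty closed exact Lagrangian that defines an object of $\WW(Y)$ is mapped onto $\Sym$ by $\pi$.
\end{cor}

\begin{proof}
Otherwise it misses $\pi^{-1}(\bar x)=C_x$ for some $\bar x\in\Sigma^\circ$, and it is the zero object by Theorem \ref{A}. But its Floer cohomology is its ordinary cohomology, which is not zero.
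\end{proof}

\begin{rem}
The signs given by the polarization matter. For $n=2$ the component of $\Lambda$ over the diagonal is a smooth $\C P^1$-bundle over $\Sigma$. It is exact, graded and spin, so with untwisted signs it would be an object violating Corollary \ref{onto}. Some restriction on $k$ is needed as well. In positive genus and characteristic $p\le n$, the algebra $k[\pi_1(\Sigma)^n\rtimes\Sn]$ has infinite global dimension, whereas $\WW(Y)$ is homologically smooth \cite{Ga}.
\end{rem}

\section{Ring structure in the symplectic cohomology}

Put $M=\Sigma^n$. We recall the product of \cite{LUX1,LUX2}. For $g\in\Sn$ let $\PP_gM$ be the space of paths $\gamma$ with $\gamma(1)=\gamma(0)g$, and let $\PP M=\bigsqcup_g\PP_gM$. Then $\Loop\Xx=[\PP M/\Sn]$ and $H_*(\Loop\Xx)=H_*(\PP M)^{\Sn}$. The product $\alpha\cdot\beta$ is obtained by intersecting the end point of $\alpha$ with the starting point of $\beta$ in $M$, and then concatenating.

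The following lemma is the orbifold form of a well known description of the loop product. For a version with cochains in the simply connected case see \cite{ABU}.

\begin{lemma}\label{HH}
There is a ring isomorphism $HH^*(C_{-*}(\Omega B\Xx))\cong H_{2n-*}(\Loop\Xx)$.
\end{lemma}

\begin{proof}
The left side is the endomorphism ring of the identity functor of the category of local systems on $B\Xx$. This is $H^*(B\Xx;\mathcal R)$, where $\mathcal R$ is the local system of algebras with fibres $C_{-*}(\Omega_bB\Xx)$. In characteristic zero it equals $H^*(M;\mathcal R)^{\Sn}$.

The pullback to $M$ of the free loop fibration of $B\Xx$ is the map $\PP M\to M$ given by the starting point. Its fibrewise product takes $\gamma\in\PP_gM$, and $\delta$ with $\delta(0)=\gamma(0)$, to the concatenation of $\gamma$ and $\delta g$. Poincar\'e duality gives $H^*(M;\mathcal R)\cong H_{2n-*}(\PP M)$, equivariantly because $\Sn$ preserves the orientation. It takes the cup product to the product $\circ$ defined by intersecting starting points and multiplying fibrewise \cite{GS,CK}.

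For $\alpha\in H_*(\PP_gM)$ we therefore have $\alpha\circ\beta=\alpha\cdot(\beta g)$. So the two products agree on invariant classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For a Weinstein manifold the closed-open map $SH^*\to HH^*(\WW)$ is a ring isomorphism \cite{Ga,CDGG}. This applies to $Y$ by section 2.1. Hochschild cohomology is Morita invariant, so Theorem \ref{A} and Lemma \ref{HH} give the result.
\end{proof}

All the rational Betti numbers of the free loop space of $S^2$ equal one. Substituting them in the generating function of \cite{LUX1} for the loop orbifold, we conclude

\begin{cor}
$$\sum_{n,i\ge0}\dim SH^{2n-i}(\Hilb^n(T^*S^2))\,y^iq^n=\prod_{j>0}\prod_{i\ge0}\frac{1+q^jy^{2i+1}}{1-q^jy^{2i}}.$$
\end{cor}

\begin{rem}
Theorem \ref{C} is a statement about graded rings. We have not compared the two Batalin--Vilkovisky operators. Nor have we shown that the map $H^*(Y)\to SH^*(Y)$ corresponds to the inclusion of the constant loops.
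\end{rem}

\end{document}
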